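# Generalized quadrangles with regular points: the mixed quadrangle conjecture and the finite case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generalized quadrangle in which all points and at least one line are regular is a Moufang quadrangle of mixed type. This proves, under a weaker hypothesis, the conjecture that the mixed quadrangles are the only ones in which all points and all lines are regular. We also prove that a finite generalized quadrangle in which all points are regular is isomorphic to $W(q)$ or $H(3,q^2)$.

## 1. Introduction

All generalized quadrangles are thick, and they may be infinite. A point $p$ is *regular* if, for every point $x$ opposite $p$, each point collinear with two points of $\{p,x\}^\perp$ is collinear with all of them. Regular lines are defined dually.

The *mixed quadrangles* are the Moufang quadrangles $\mathsf W(\mathbb K,\mathbb K';L,L')$, called indifferent in [TW]. As in [SVM], they include the symplectic quadrangles in characteristic 2. They form a self-dual class, and all their points and lines are regular.

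### Previous results

It has been conjectured that every generalized quadrangle in which all points and lines are regular is mixed; see [VM, Appendix E, Problem 8] and [SVM, §2.3]. Struyve and Van Maldeghem [SVM, Main Results 1 and 2] proved this under the additional assumption that the dual nets at the points satisfy a little Desargues axiom (LD) or the Veblen–Young axiom (VY). Earlier, Schroth [Sc] had shown that a quadrangle in which all points are projective is symplectic.

Finite quadrangles of order $(s,t)$ in which all points are regular were determined by Benson [B] when $s=t$. For $s\ne t$ they were determined by Thas and Van Maldeghem [TVM] under the additional assumption (VY). The unconditional problem is recorded as open in [SVM, §2.3]. The more recent work of J. A. Thas [Th] on the dual situation assumes a translation group. To my knowledge, both problems have remained open.

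### New results

**Theorem A.** *A generalized quadrangle is mixed if and only if all its points and at least one of its lines are regular.*

Thus (LD) can be deleted from Main Result 2 of [SVM], and regularity is needed for only one line.

**Theorem B.** *A finite generalized quadrangle in which all points are regular is isomorphic to $W(q)$ or $H(3,q^2)$ for some prime power $q$.*

We do not classify the infinite quadrangles in which all points, but no lines, are regular.

### Results used

A regular line $Q$ is an *axis of symmetry* if the group of collineations fixing all lines that meet $Q$ is transitive on $N\setminus Q$ for each line $N\neq Q$ meeting $Q$.

A *Moufang set* on a set $X$, with $|X|\geq 3$, is a family $(U_a)_{a\in X}$ of permutation groups, called root groups, such that $U_a$ fixes $a$, is regular on $X\setminus\{a\}$, and satisfies $U_b^{\,t}=U_{bt}$ for all $t\in U_a$ and $b\in X$. Once a zero is chosen, $U_a$ makes $X\setminus\{a\}$ a group. The Moufang set is *special* if, for distinct points $0,\infty$, negation in $X\setminus\{\infty\}$ with zero $0$ agrees on $X\setminus\{0,\infty\}$ with negation in $X\setminus\{0\}$ with zero $\infty$. This is the usual condition $(-a)\tau=-(a\tau)$.

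We use three published results.

* **(F1)** A generalized quadrangle in which all lines are axes of symmetry and some point is regular is mixed. This follows from [Te] and [TW, 21.10]; see [SVM, §2.3].
* **(F2)** Every finite special Moufang set is isomorphic to a projective line $\mathbb F_q\cup\{\infty\}$, with the unipotent subgroups of $\mathrm{PSL}_2(q)$ as root groups [DS, Se].
* **(F3)** Suppose all points of a finite generalized quadrangle of order $(s,t)$ are regular. If $s=t$, it is $W(s)$ ([B], [PT, 5.2.1]). If $s\neq t$ and all the dual nets at its points satisfy (VY), it is $H(3,s)$ [TVM].

The passage from a closure condition to a group in Lemma 1 is the classical method of web geometry, due to Thomsen and Reidemeister. The use of commuting involutions in Lemma 3 is in the spirit of Gleason [G].

**We prove both theorems in dual form. From now on, $\Gamma$ is a generalized quadrangle in which all lines are regular.**

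## 2. Grids, cubes and nets

Lines are viewed as sets of points, and maps act on the right. For opposite lines $L,M$, the perspectivity $[L,M]$ sends each point of $L$ to the point of $M$ collinear with it. We put $[L,L]=1$ and $[L,M,N]=[L,M][M,N]$, and similarly for longer sequences.

A *grid* consists of two families of pairwise opposite lines that cover the same point set, with each line of one family meeting each line of the other. By regularity, two opposite lines $L,M$ lie in a unique grid, whose families are $\{L,M\}^\perp$ and $\{L,M\}^{\perp\perp}$. Since $\Gamma$ has no triangles, a line containing two points of a grid is a line of that grid.

### Cubes

Fix a point $p$, and let $\Omega$ be the set of points opposite $p$. For a line $P$ through $p$, put $P^*=P\setminus\{p\}$, and let $\pi_P:\Omega\to P^*$ send each point to the point of $P$ collinear with it.

A *$P$-line* is a line meeting $P$ in a single point, different from $p$. Its other points lie in $\Omega$. The $P$-lines partition $\Omega$, and every line that meets $\Omega$ is a $P$-line for exactly one $P$. On the part of a $P$-line in $\Omega$, the map $\pi_P$ is constant, while $\pi_Q$ is a bijection onto $Q^*$ for every other line $Q$ through $p$.

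A *$PQ$-plane* is a grid containing $P$ and $Q$. Each point of $\Omega$ lies in a unique $PQ$-plane, namely the grid determined by $Q$ and the $P$-line through that point. The lines of this grid other than $P,Q$ are $P$-lines and $Q$-lines. Hence the equivalence relations "lying on the same $P$-line" on $\Omega$ commute pairwise as $P$ varies.

For distinct lines $P,Q,R$ through $p$, the product of the three relations is therefore an equivalence relation. We call its classes *$PQR$-cubes*, or cubes at $p$. A line or plane *belongs to* a cube if its points in $\Omega$ do.

In a $PQR$-cube $C$, every $R$-line meets every $PQ$-plane, because the relations commute. They meet only once, because an $R$-line is not a line of that grid. The same holds with $P,Q,R$ permuted. Recording the $QR$-plane, the $PR$-plane and the $PQ$-plane through a point thus identifies $C$ with a product of three sets. In these coordinates the $P$-, $Q$- and $R$-lines of $C$ are $(*,y,z)$, $(x,*,z)$ and $(x,y,*)$.

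**Lemma 1.** *The three coordinate sets of $C$ and the sets $P^*,Q^*,R^*$ can be identified with an abelian group so that, on $C$,*
$$\pi_P=y+z,\qquad \pi_Q=x+z,\qquad \pi_R=x+y.$$

*Proof.* Write $\pi_P=a(y,z)$, $\pi_Q=b(x,z)$ and $\pi_R=c(x,y)$. Each function is bijective in each of its variables. We claim that
$$a(y,z)=a(y',z')\ \text{ and }\ b(x,z')=b(x',z)\quad\Longrightarrow\quad c(x,y)=c(x',y').\tag{1}$$

This is trivial if $z=z'$. Otherwise $x\ne x'$ and $y\neq y'$, and the lines $(*,y,z)$ and $(x,*,z')$ are opposite. Both meet each of the three lines
$$(*,y',z'),\qquad (x',*,z),\qquad (x,y,*).$$
Here one intersection lies on $P$ and one on $Q$, by hypothesis. The line $(x',y',*)$ meets the first two of these three lines, so by regularity it meets the third. Distinct $R$-lines can meet only on $R$. This proves (1).

Define permutations $\beta_{z,z'}$ and $\gamma_{y,y'}$ of the first coordinate set by
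$$b(x,z')=b(x\beta_{z,z'},z),\qquad c(x,y)=c(x\gamma_{y,y'},y').$$
Then
$$\beta_{z',z''}\beta_{z,z'}=\beta_{z,z''},\qquad \gamma_{y,y'}\gamma_{y',y''}=\gamma_{y,y''}.$$
By (1), $\beta_{z,z'}=\gamma_{y,y'}$ whenever $a(y,z)=a(y',z')$. So the $\beta$'s and the $\gamma$'s form the same set $A$, and in either description one of the two subscripts can be prescribed. In particular, $A$ is sharply transitive.

Any two elements of $A$ can be written as $\gamma_{y,y'}=\beta_{z,z'}$ and $\gamma_{y',y''}=\beta_{z',z''}$, with $a(y,z)=a(y',z')=a(y'',z'')$. Their product in either order is $\gamma_{y,y''}=\beta_{z,z''}$. As $A$ is also closed under inverses, it is a regular abelian group.

Identify the first coordinate set with $A$. Fix $y_0,z_0$, and label $y$ by $\gamma_{y,y_0}$ and $z$ by $\beta_{z_0,z}$. Then $c(x,y)=c(x+y,y_0)$ and $b(x,z)=b(x+z,z_0)$. By (1), $a(y,z)=a(y',z')$ implies $y+z=y'+z'$. The converse follows because $a$ is bijective in each variable. Labelling $P^*,Q^*,R^*$ accordingly proves the lemma. ∎

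Let $U_P(C)$ be the group of translations of $P^*$ in these coordinates, extended to fix $p$. It consists of the maps $a(y,z)\mapsto a(y,z')$ for fixed $z,z'$, so it does not depend on the labelling. Define $U_Q(C)$ and $U_R(C)$ likewise. The three groups are isomorphic. The origin of the coordinates can be placed at any point of $C$.

Suppose a line $L$ meets a grid $w$ in a single point, and let $J,K$ be the lines of $w$ through that point. We write $C(w,L)$ for the $JLK$-cube to which $w$ belongs.

### The net at a line

For a line $J$, define the net $\mathcal N_J$ as follows. Its *nodes* are the grids containing $J$. Its *net lines* are the lines other than $J$ that meet $J$. A node lies on a net line if the grid contains that line. The *direction* of a net line $L$ is the point $d(L)=L\cap J$.

Each node lies on one net line of each direction. Two net lines with different directions share exactly one node. Distinct nodes $u,v$ are *adjacent* if they lie on a common net line, which we denote by $uv$. A *triangle* is a triple of pairwise adjacent nodes not on one net line. The dual of $\mathcal N_J$ is the dual net associated with the regular point $J$ of the dual of $\Gamma$.

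Let $L,K$ be distinct net lines with the same direction. Coordinatize a $JLK$-cube by Lemma 1, with $(P,Q,R)=(J,L,K)$. Its $JL$-planes are nodes $u_z$ on $L$, and its $JK$-planes are nodes $w_y$ on $K$. The nodes $u_z$ and $w_y$ share the net line $M_{yz}=(*,y,z)$. Apart from $L$ and $K$, there are no other net lines through these nodes. This gives the first of the following facts, and the formula $\pi_L=x+z$ gives the second.

* **(N1)** The nodes on $L$ adjacent to $w_y$ are exactly the $u_z$. The nodes on $K$ adjacent to $u_z$ are exactly the $w_y$. Moreover $d(u_zw_y)=y+z$.
* **(N2)** For every $y$, the map $[L,M_{yz},M_{yz'},L]$ is translation by $z'-z$.

For a node $w$ not on a net line $L$, put $T(L,w)=U_L(C(w,L))$.

**Lemma 2.** *Let $u,v$ be distinct nodes of $\mathcal N_J$ on a net line $L$. There is a permutation group $A(u,v)$ on $L$ with the following properties.*

*(a) For every net line $M\ne L$ through $u$, the perspectivity $[M,L]$ carries $T(M,v)$ to $A(u,v)$.*

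*(b) For every cube $C$ having $u$ and $v$ as $JL$-planes, $U_L(C)=A(u,v)$.*

*Proof.* Let $A(u,v)$ consist of the identity and all maps $[L,uw,wv,L]$, where $u,v,w$ is a triangle.

(a) By (N1) and (N2), applied to $C(w,L)$, we can replace $w$ by a node on $M$ without changing the map $[L,uw,wv,L]$. Thus
$$A(u,v)=\{[L,M,N,L]: N\text{ is a net line through }v\text{ opposite }M\}.$$
By (N2), $T(M,v)$ consists of the maps $[M,N,L,M]$ for the same lines $N$. This proves (a). In particular $A(u,v)$ is a group, and taking inverses shows that $A(u,v)=A(v,u)$.

(b) Consider a triangle $u,v,w$, with $M=uw$ and $N=vw$. By (a), the maps $[M,L]$ and $[M,N]$ carry $T(M,v)$ to $A(u,v)$ and $A(w,v)$, respectively. Since $[M,L,N,M]$ lies in $T(M,v)$, it follows that $[L,N]$ carries $A(u,v)$ to $A(w,v)$.

By symmetry in the triangle, $[M,L]$ carries $A(u,w)$ to $A(u,v)$. By (a), its inverse $[L,M]$ carries $T(L,w)$ to $A(u,w)$. Hence $T(L,w)=A(u,v)$. By (N1), every cube in (b) equals $C(w,L)$ for such a node $w$. ∎

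## 3. Proof of Theorem A

A *cube on the flag $(p,P)$* is a $PQR$-cube at $p$, for some $Q,R$. Call the flag *even* if $U_P(C)$ has exponent 2 for every cube $C$ on it.

**Lemma 3.** *If $(p,P)$ is even, then $U_P(C)$ is the same permutation group for all cubes $C$ on $(p,P)$.*

*Proof.* Let $\mathcal V$ be the set of lines through $p$ other than $P$. Fix a $P$-line $\ell$ and put $e=\ell\cap P$. Each cube on $(p,P)$ defines an addition on $P^*$ with zero $e$.

It suffices to show, for every $\ell$, that all such cubes containing $\ell$ define the same addition. Indeed, two $P$-lines through different points of $P$ lie in a common plane, and hence in a common cube. Two $P$-lines through the same point can be compared through a third.

Fix $k,k'\in P^*$ with $e,k,k'$ distinct. All other sums are determined by the exponent being 2. For distinct $R,S\in\mathcal V$, let $s(R,S)=s(S,R)$ be the sum $k+k'$ defined by the $PRS$-cube containing $\ell$. Fix any $O\in\mathcal V$. It is enough to show that $s(O,R)$ is independent of $R\neq O$.

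**Step 1: two groups of permutations.** For $R\in\mathcal V$ and $m\in P^*$, let $R_m$ send each $P$-line to the $P$-line through $m$ in the same $PR$-plane. On the set $F$ of $P$-lines through $e$, define
$$t_R(m)=R_mO_e.$$
This is a permutation of $F$ with inverse $O_mR_e$, and $t_O(m)=1$.

For $R\ne S$ we have $t_R(m)t_S(m)^{-1}=R_mS_e$. This map preserves each $PRS$-cube. In coordinates on such a cube with $e=0$, it is
$$t_R(m)t_S(m)^{-1}:\ (*,y,-y)\longmapsto(*,\,y+m,\,-y-m).\tag{2}$$

Put $g_R=t_R(k)$ and $h_R=t_R(k')$. By (2) and evenness, the permutations $g_Rg_S^{-1}$ and $h_Rh_S^{-1}$ commute and have square 1. Taking $S=O$ shows that $g_R$ and $h_R$ commute and have square 1. It follows that all the $g_R$ commute with one another, as do all the $h_R$.

The set $G=\{g_R:R\in\mathcal V\}$ is transitive on $F$. Indeed, for $f,f'\in F$, the opposite lines $f$ and $f'O_k$ lie in a $PR$-plane for some $R$, and then $fg_R=f'$. The group generated by $G$ is abelian and transitive, hence regular, and so it equals $G$. Likewise $H=\{h_R:R\in\mathcal V\}$ is an abelian group.

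The same argument, with $(k,k')$ in place of $(e,k)$, shows that the maps $R_{k'}O_k$ form a group on the $P$-lines through $k$. Since
$$g_Rh_R=g_R^{-1}h_R=O_k(R_{k'}O_k)O_e,$$
the set $\{g_Rh_R:R\in\mathcal V\}$ is also a group. Therefore
$$h_Rg_S=g_R\,(g_Rh_R)(g_Sh_S)\,h_S\in GH.$$
Hence $GH$ is a group.

**Step 2: commutators.** The groups $\langle g_R,h_S\rangle$ and $\langle g_S,h_R\rangle$ centralize each other. Also
$$1=(g_Rg_Sh_Rh_S)^2=(g_Rh_S)^2(g_Sh_R)^2.$$
So the commutator $c=(g_Rh_S)^2$ lies in both groups, and it commutes with each of $g_R,g_S,h_R,h_S$. Call $R$ and $S$ *compatible* if $c=1$. The displayed identity shows that this relation is symmetric.

Suppose $R$ and $S$ are not compatible. By Step 1 we can write $c=g_Th_{T'}$, where $T,T'$ are not both $O$. Then $g_T=ch_{T'}$ commutes with $h_R$ and $h_S$. Similarly, $h_{T'}=g_Tc$ commutes with $g_R$ and $g_S$. Thus some element of $\mathcal V\setminus\{O\}$ is compatible with both $R$ and $S$.

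It therefore remains to prove that $s(O,R)=s(O,S)$ for distinct compatible $R,S\ne O$.

**Step 3: compatible pairs.** Put $m=s(O,R)$ and $n=s(R,S)$. By symmetry between $R$ and $S$, it suffices to prove that $m=n$. The lines
$$\ell_1=\ell\, t_R(m)=\ell g_Rh_R,\qquad \ell_2=\ell\, t_R(n)$$
belong to the $POR$-cube $C$ containing $\ell$. By (2) and compatibility,
$$\ell_2\,t_S(n)^{-1}=\ell g_Rg_Sh_Rh_S=\ell_1g_Sh_S.\tag{3}$$
Hence $\ell_1$ and $\ell_2$ also belong to a common $POS$-cube $C'$.

Suppose $m\ne n$. Then $\ell_1,\ell_2$ are distinct lines through $e$, so they lie in distinct $PO$-planes. Both planes belong to $C$ and to $C'$. Lemma 2(b), with $(J,L)=(O,P)$, gives $U_P(C)=U_P(C')$. So $k+k'=m$ also holds in the addition defined by $C'$, and
$$\ell_1g_Sh_S=\ell_1t_S(m)=\ell_1t_S(m)^{-1}.$$
Now (3) reads $\ell\,t_R(n)t_S(n)^{-1}=\ell\,t_R(m)t_S(m)^{-1}$. By (2) this forces $n=m$, a contradiction. ∎

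**Proposition 4.** *If $\Gamma$ has an even flag, then every line of $\Gamma$ is an axis of symmetry.*

*Proof.* Let $(p,P)$ be even, and let $U$ be the group given by Lemma 3. Let $Q\neq P$ be a line through $p$. We show that $Q$ is an axis of symmetry and that every flag on $Q$ is even. Repeating this argument proves the proposition, because $\Gamma$ is connected.

For $\delta\in U$, define $\varphi_\delta:\Omega\to\Omega$ by moving each point along its $Q$-line so that its image under $\pi_P$ is moved by $\delta$. On every $PQR$-cube this map is a translation $(x,y,z)\mapsto(x,y+\delta,z)$. Thus $\varphi_\delta$ permutes the $R$-lines for every line $R$ through $p$, including $P$ and $Q$. In particular, it preserves collinearity on $\Omega$.

Two distinct $R$-lines meet on $R$ if and only if no point of the first in $\Omega$ is collinear with a point of the second in $\Omega$. So $\varphi_\delta$ induces a permutation of each $R^*$, and extends to a collineation fixing $p$ and all lines through $p$. It also fixes all $Q$-lines.

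The maps $\varphi_\delta$ form a group $\Sigma\cong U$. This group is transitive on the points in $\Omega$ of each $Q$-line. By projection, it is transitive on $R^*$ for each $R\ne Q$. So $Q$ is an axis of symmetry.

Now take any $q\in Q$ and any $QRS$-cube at $q$, coordinatized in this order. Each element of $\Sigma$ fixes all its $Q$-lines and permutes its $RS$-planes. It therefore acts as $(x,y,z)\mapsto(x',y,z)$, where $x'$ depends only on $x$. It also permutes the fibres of $\pi_R=x+z$, so $x'-x$ is constant. By transitivity, the group of the cube is a quotient of $\Sigma$, and hence has exponent 2. Thus $(q,Q)$ is even. ∎

*Proof of Theorem A.* Mixed quadrangles have the stated property. For the converse, in dual form, suppose that $\Gamma$ has a regular point $p$.

In any $PQR$-cube at $p$, the points $(0,0,0)$ and $(a,a,-a)$ have the same images under $\pi_P$ and $\pi_Q$. By regularity of $p$, they have the same image under $\pi_R$. Thus $2a=0$ for all $a$, and the flags on $p$ are even. By Proposition 4 and (F1), $\Gamma$ is mixed, and so is its dual. ∎

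## 4. Moufang sets attached to the net

In this section we assume only that all lines of $\Gamma$ are regular.

Write a grid as $u=X\times Y$, identifying each line $X\times\{b\}$ with $X$ and each line $\{a\}\times Y$ with $Y$. Let $L$ be a line meeting $u$ in a single point $(a,b)$, and put $P=X\times\{b\}$ and $Q=\{a\}\times Y$. The cube $C=C(u,L)$ gives groups
$$U(u,L)=U_P(C)\ \text{ on }X,\qquad U'(u,L)=U_Q(C)\ \text{ on }Y,$$
which fix $a$ and $b$, respectively.

For a point $r\notin u$, the points of $u$ collinear with $r$ form the graph of a bijection $f_r:X\to Y$. As $L$ runs over the lines through $r$ that meet $u$, we therefore obtain families of groups
$$\mathbb M(u,r)=(U_a)_{a\in X},\qquad \mathbb M'(u,r)=(U'_b)_{b\in Y}.$$

**Lemma 5.** *(a) If $r,r'\notin u$ lie on a line that meets $u$, then $\mathbb M(u,r)=\mathbb M(u,r')$ and $\mathbb M'(u,r)=\mathbb M'(u,r')$.*

*(b) Each $\mathbb M(u,r)$ is a Moufang set with abelian root groups.*

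*Proof.* For any $L,P,Q$ as above, coordinatize the $PQL$-cube $C(u,L)$ so that $u$ is the plane $z=0$. The point $(x,y,0)$ has $X$-coordinate $y$ and $Y$-coordinate $x$, and it is collinear with the point $x+y$ of $L$. This has two consequences.

(i) If $J\ne P$ is a line of $u$ in the family of $P$, then $[L,J]$ carries $U_L(C(u,L))$ to $U(u,L)$.

(ii) If $r\in L\setminus u$, then $f_r$ is the map $y\mapsto r-y$ on $X\setminus\{a\}$.

(a) Let $L=rr'$, let $a$ be any element of $X$, and put $M=\{a\}\times Y$. Let $N,N'$ be the lines through $r,r'$, respectively, that meet $M$. We must show that $U(u,N)=U(u,N')$. If $L$ meets $M$, then $N=N'=L$.

Otherwise, let $v$ be the grid determined by $L$ and $M$. Let $J$ be the line of $u$ through $L\cap u$ that meets $M$. In the net $\mathcal N_M$, the grids $u,v$ are distinct nodes on $J$, and $N,N'$ are net lines through $v$ other than $J$. By Lemma 2(a) and (i), both $U(u,N)$ and $U(u,N')$ equal the group $A(v,u)$ on $J$. The argument for $\mathbb M'$ is symmetric.

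(b) Applying (ii) to each line through $r$ that meets $u$ shows that $f_r$ carries $\mathbb M(u,r)$ to $\mathbb M'(u,r)$. Fix one such line $L$, and let $r'\in L\setminus u$. By (a), the permutation $f_rf_{r'}^{-1}$ preserves the family $\mathbb M(u,r)$. By (ii), it is translation by $r'-r$. These permutations exhaust $U(u,L)$. So every group of the family preserves the family, as required. ∎

Now let $u,v$ be adjacent nodes of $\mathcal N_J$, and identify $X$ with $J$. The points of $v$ outside $u$ are those not on $J$ or $uv$. Every line of $v$ meets $u$. By Lemma 5(a), the Moufang set $\mathbb M(u,r)$ on $J$ is therefore the same for all $r\in v\setminus u$. Denote it by $\mathbb M(u,v)$.

**Lemma 6.** *(a) $\mathbb M(u,v)=\mathbb M(v,u)$, and the three pairs of nodes in a triangle give the same Moufang set.*

*(b) Let $u,u'$ lie on one net line, and let $w,w'$ lie on a different net line with the same direction $a$. If three of the pairs $\{u,w\},\{u,w'\},\{u',w\},\{u',w'\}$ are adjacent, then so is the fourth, and*
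$$d(uw)+d(u'w')=d(uw')+d(u'w).$$
*Here the addition on $J\setminus\{a\}$ comes from the root group $U_a$ of $\mathbb M(u,w)$, with any choice of zero.*

*(c) Each $\mathbb M(u,w)$ is special.*

*Proof.* (a) Let $a\in J$ be different from $d(uv)$, and let $K$ be the net line through $v$ with direction $a$. Choosing $r\in K\setminus J$ shows that the root group $U_a$ of $\mathbb M(u,v)$ is $U_J(C(u,K))$. The cube $C(u,K)$ contains the line $uv$, so it also has $v$ as a plane. Thus
$$U_a=U_J(C),\quad\text{where $C$ is the cube at $a$ having $u$ and $v$ as planes.}\tag{4}$$
This description is symmetric in $u$ and $v$. The one remaining root group is determined by the others through conjugation, so $\mathbb M(u,v)=\mathbb M(v,u)$.

For a triangle $u,v,w$, choose a point $r$ of the line $vw$ that is not on $J$. Then $\mathbb M(u,v)=\mathbb M(u,r)=\mathbb M(u,w)$.

(b) This follows from (N1) and (4).

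(c) The root groups generate a 2-transitive group of automorphisms of $\mathbb M(u,w)$. So it suffices to consider the point $0=d(uw)$ and any other point $\infty\in J$.

Use the notation of (N1) in the cube at $\infty$ having $u=u_0$ and $w=w_0$ as planes. For $b\neq0$, the net lines $u_0w_0$ and $u_{-b}w_b$ are distinct and have direction $0$. Furthermore,
$$d(u_0u_{-b})=d(w_0w_b)=\infty,\qquad d(u_0w_b)=b,\qquad d(w_0u_{-b})=-b.$$
By (a), all these pairs give the Moufang set $\mathbb M(u,w)$. By (b), we have $b\oplus(-b)=\infty\oplus\infty=\infty$, where $\oplus$ is the addition defined by $U_0$ with zero $\infty$. So the two negations agree. ∎

## 5. Proof of Theorem B

Suppose $\Gamma$ is finite, and let $J$ be any line. By (F3), it suffices to prove (VY) for the dual of $\mathcal N_J$. That axiom says that a line meeting two sides of a triangle in distinct points also meets the third side. In $\mathcal N_J$ it reads as follows.

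> If $u,v,u'$ and $u,v,v'$ are triangles, then $u'$ and $v'$ are equal or adjacent.

We may assume that $v'$ lies on neither $uu'$ nor $vu'$. Put $L=uu'$ and $M=vv'$. These net lines are distinct. If they have the same direction, Lemma 6(b) gives the conclusion. Otherwise they share a node $o$, which is different from $u,u',v,v'$.

Consider the bipartite graph whose parts are the nodes other than $o$ on $L$ and on $M$, with edges given by adjacency. Let $\Delta$ be the connected component containing $u,u',v,v'$, and let $\Delta_L,\Delta_M$ be its two parts.

Each edge of $\Delta$ forms a triangle with $o$. By Lemma 6(a) and connectedness, all edges of $\Delta$ give the same Moufang set $\mathbb M$ on $J$. By Lemma 6(c) and (F2), we can identify $\mathbb M$ with the projective line over some field $\mathbb F_q$. By 2-transitivity we may assume that $d(L)=\infty$ and $d(M)=0$.

For $y\in\mathbb F_q^\times$, the net lines with direction $y$ define a bijection $m_y:\Delta_L\to\Delta_M$. Every edge of $\Delta$ arises in this way. We claim that
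$$m_y\,m_z^{-1}\,m_y=m_{y^2/z}\qquad(y,z\in\mathbb F_q^\times).\tag{5}$$

This is clear if $y=z$. Otherwise, take $x_0\in\Delta_L$ and put
$$x_1=x_0m_y,\qquad x_2=x_1m_z^{-1},\qquad x_3=x_2m_y.$$
The net lines $x_0x_1$ and $x_2x_3$ are distinct and have direction $y$. Also
$$d(x_0x_2)=\infty,\qquad d(x_1x_3)=0,\qquad d(x_1x_2)=z.$$
By Lemma 6(b), $x_0$ and $x_3$ are adjacent. Put $d=d(x_0x_3)$. The root group $U_y$ of the projective line acts by translations in the coordinate $\xi\mapsto1/(\xi-y)$. So the equation in Lemma 6(b) becomes
$$\frac1{d-y}+\frac1{z-y}=0-\frac1y.$$
Its solution is $d=y^2/z$, which proves (5).

Let $\omega$ generate the cyclic group $\mathbb F_q^\times$, and put $\mu_n=m_{\omega^n}$ for $n\in\mathbb Z$. By (5),
$$\mu_{n+1}\mu_n^{-1}=\mu_n\mu_{n-1}^{-1}.$$
Hence $\mu_n=\sigma^n\mu_0$ for a fixed permutation $\sigma$ of $\Delta_L$. The set of neighbours of a vertex $x\in\Delta_L$ is therefore the image under $\mu_0$ of the $\langle\sigma\rangle$-orbit of $x$. In particular, two vertices of $\Delta_L$ with a common neighbour have the same neighbours.

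The vertices $u$ and $u'$ have the common neighbour $v$, and $v'$ is a neighbour of $u$. So $v'$ is a neighbour of $u'$. This proves (VY), and Theorem B follows from (F3). ∎
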